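# Tight bounds on the communication complexity of a noiseless quantum channel with $m$-outcome measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sending an $N$-level quantum state and measuring it can be imitated exactly by a classical message of finite mean length. We determine this length, to leading order in $N$, for every number of measurement outcomes. With $m\le N$ outcomes it is $N[m\log_2m-(m-1)\log_2(m-1)]$ bits. The formula extends to generalized measurements, for which $m-1$ is replaced by the robustness of measurement. It also gives, to leading order, the lower bound $n2^n$ conjectured by Montina and Wolf for $n$ qubits. For fixed $m$, we find the optimal limiting distribution of the message length and show that feedback from the receiver lowers the leading term. With two outcomes, feedback reduces the cost from $2N$ to $N$ bits, and both values are optimal.

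## I. Introduction

A few qubits can do the work of exponentially many bits in a distributed task [1]. How large can the saving be if the receiver extracts only a short answer? A natural benchmark is the communication complexity of the channel [2], that is, the least classical communication that reproduces the statistics of preparing, sending and measuring a state.

For a noiseless channel of dimension $N$, Montina and Wolf [3] bounded this quantity through a dual maximization problem. For measurements made of a rank-1 event and its complement, they obtained about $1.15$, $1.88$ and $2.46$ bits for $N=2,3,4$. They also conjectured the lower bound $N\log N$ for the channel, and later derived half of it from two unproved hypotheses [4]. The unconditional lower bounds are linear in $N$ [5–7]. In particular, Montina [6] reduced the bound $N-1$ for two outcomes to the complex double cap conjecture. The real conjecture has recently been proved [8], and the complex one is treated in Ref. [9].

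As for upper bounds, no message of bounded length suffices for $N\ge4$ [10]. Castellano, Sekatski and Brunner [11] gave an exact one-way protocol using about $3N\log N$ bits on average. The order $N\log N$ had been reached earlier with two-way communication [12]. These works leave a factor of order $\log N$ between the bounds, even for two outcomes.

In this paper, we close the gap for every number of outcomes and identify the leading constant. Throughout, $\log$ has base 2 and $N$ is sufficiently large.

The scenario is as follows. Alice chooses a pure state $\psi$ in $\mathbb C^N$. Bob chooses a measurement $M=(M_s)$, a finite family of positive operators summing to the identity. He must output $s$ with probability exactly
$$p_s=\langle\psi|M_s|\psi\rangle .$$
The parties share a random variable $\omega$, and Alice sends a word $k$ of a prefix code, which may depend on $\omega$. All maps in a protocol are measurable. The cost is the mean length $\ell$ of $k$, maximized over $\psi$. We write $\mathcal C_{ch}$ for the optimal cost, and $\mathcal C_{ch}^{asym}$ for the optimal cost per copy in a parallel simulation of many copies. Our lower bounds hold for the entropy of $k$ given $\omega$, so the results also apply to the entropic cost used in Refs. [2,3].

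**Definition.** The set $\mathcal M_\kappa$ contains the measurements such that
$$\sum_s\|M_s\|\le1+\kappa .$$

The quantity $\sum_s\|M_s\|-1$ is the robustness of measurement [13]. Every $m$-outcome measurement belongs to $\mathcal M_{m-1}$, and every measurement belongs to $\mathcal M_{N-1}$. Let
$$g(\kappa)=\int_0^1\log\Big(1+\frac\kappa v\Big)dv=(\kappa+1)\log(\kappa+1)-\kappa\log\kappa. \tag{1}$$

**Theorem 1.** *There is an absolute constant $C$ such that, for every real $\kappa\in[1,N-1]$ and measurements in $\mathcal M_\kappa$,*
$$Ng(\kappa)\left(1-C\sqrt{\frac{\kappa\log N}{N}}\right)\le\mathcal C_{ch}^{asym}\le\mathcal C_{ch}\le Ng(\kappa)+C\sqrt N\log^{3/2}N. \tag{2}$$
*For integer $\kappa=m-1$, the lower bound already holds for projective measurements made of $m-1$ rank-1 events and their complement.*

Thus two, three and four outcomes cost $2N$, $2.754\ldots N$ and $3.245\ldots N$ bits, up to $o(N)$. The first case is the process studied in Ref. [3].

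A complete projective measurement can be coarse-grained to any $m\le N$ outcomes. Taking $m-1=\lfloor N/\log^3N\rfloor$, we get for complete projective measurements
$$\mathcal C_{ch}^{asym}\ge N\log N-O(N\log\log N). \tag{3}$$
This is the conjecture of Ref. [3] to leading order. Since the cost is monotone in $\kappa$, it also follows that both costs equal $(1+o(1))Ng(\kappa)$ uniformly in $\kappa\in[1,N-1]$.

The integrand in Eq. (1) describes the optimal message length itself.

**Theorem 2.** *Fix $\kappa\ge1$ and $x>0$. For uniformly distributed $\psi$, any sequence of exact protocols for $\mathcal M_\kappa$ satisfies*
$$\liminf_{N\to\infty}\Pr(\ell>xN)\ge\min\Big\{1,\frac{\kappa}{2^x-1}\Big\}.$$
*A single sequence of protocols attains this limit for all $x$ and all $\psi$.*

Finally, let us allow Bob to reply. We count the bits sent in both directions and maximize their mean number over both inputs.

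**Theorem 3.** *For fixed $m$, two-way communication simulates all $m$-outcome measurements exactly with $N\log m+O(N^{4/5}\log N)$ bits on average. For $m=2$, every two-way protocol needs $N-O(\log N)$ bits.*

## II. Orthogonality

Let $\mathbb P$ be the space of rays of $\mathbb C^N$, with invariant probability measure $\mu$ and Fubini–Study distance. We represent rays by unit vectors. Two Borel sets $A,B\subset\mathbb P$ are called *separated* if a uniformly random orthogonal pair of rays lies in $A\times B$ with probability zero.

We need a two-set inequality of double cap type. Sharp inequalities of this type are the subject of Refs. [8,9]. A version that loses a polynomial factor is enough here, and we prove it directly. The logarithmic transport cost in the proof is borrowed from Oliker [14], who takes the opposite extremum.

**Lemma 1.** *Let $d=N-2$. If $A$ and $B$ are separated, then*
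$$\mu(A)^{1/d}+\mu(B)^{1/d}\le(d+1)^{1/d}.$$

*Proof.* We first reduce to compact sets. The average of $1_A(Ua)$ over the unitaries $U$ within distance $r$ of the identity tends to $1_A(a)$ in $L^1$. Hence it converges almost everywhere along a sequence $r\to0$, which can be chosen to work for $B$ as well. Discard the exceptional points. If two remaining points $a\in A$ and $b\in B$ were orthogonal, then $(Ua,Ub)\in A\times B$ for a set of unitaries of positive measure, contrary to separation.

By inner regularity, we may therefore assume that $A$ and $B$ are compact, have positive measure, and contain no orthogonal pair $(a,b)$. Choose compact neighborhoods $A'$ and $B'$ that still contain no such pair.

The function $\chi(a,b)=\ln|\langle a|b\rangle|$ is smooth near $A'\times B'$. Kantorovich duality [15, Theorem 5.10] gives a coupling $\pi$ of the uniform distributions on $A$ and $B$, and functions
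$$u(a)=\min_{b\in B'}[\chi(a,b)-v(b)],\qquad v(b)=\min_{a\in A'}[\chi(a,b)-u(a)],$$
such that $u+v=\chi$ holds $\pi$-almost surely. These functions are locally semiconcave, hence twice differentiable almost everywhere [15, Theorem 14.1].

Call a pair $(a,b)\in A\times B$, and also its point $a$, *regular* if $u(a)+v(b)=\chi(a,b)$ and both second derivatives exist. Choose phases so that $\gamma=\langle a|b\rangle>0$. Since $\chi-u-v$ is minimal at a regular pair,
$$\nabla u(a)=b/\gamma-a\in a^\perp,\qquad|\nabla u(a)|\le1/\gamma. \tag{4}$$

Suppose that a subspace $E$ contains $a$ and is orthogonal to $\nabla u(a)$. For every $a'\in A$ contained in $E$, we have $\langle a'|b\rangle=\gamma\langle a'|a\rangle$, and so
$$u(a')\le\chi(a',b)-v(b)=u(a)+\ln|\langle a'|a\rangle|.$$
Thus $a$ is the unique maximizer of $u$ among these points. In particular, *each subspace contains at most one regular point at which the restriction of $u$ is stationary*. Taking $E=\mathbb C^N$, we see that $a=b$ for at most one regular pair, which we discard.

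The space $W_0=\{a,b\}^\perp$ then has complex dimension $d$. Let $-S$ and $-S'$ be the real Hessians of $u$ and $v$ restricted to $W_0$. For $x,y\in W_0$, the value of $\chi$ at the rays of $a+x$ and $b+y$ is, to second order,
$$\ln\gamma+\gamma^{-1}\mathrm{Re}\langle x|y\rangle-\tfrac12|x|^2-\tfrac12|y|^2 .$$
Minimality gives
$$\begin{pmatrix}S-I&\gamma^{-1}I\\\gamma^{-1}I&S'-I\end{pmatrix}\ge0.$$
Hence $S,S'\ge I$ and $S'\ge\gamma^{-2}S^{-1}$. Writing $D=\gamma^{2d}\det S$ and $D'=\gamma^{2d}\det S'$, we have $DD'\ge1$.

We now count stationary points in a random subspace of dimension $j+1$, where $1\le j\le d$. A semiconcave function agrees with a $C^2$ function outside a set of arbitrarily small measure [16]. Thus, up to arbitrarily small measure, $A$ is covered by a compact set $K$ of regular points on which $u$ and its first two derivatives agree with those of a $C^2$ function.

For a ray $a$ in $E$, put $W=E\cap a^\perp$. Let $\nabla_W$ and $H_W$ be the gradient and Hessian of that $C^2$ function restricted to $W$. With $\mu_E$ the uniform distribution on the rays of $E$, define
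$$Z_r(E)=r^{-2j}\int_K1\{|\nabla_W|<r\}\,|\det H_W|\,d\mu_E(a).$$

As $r\to0$, the points contributing to this integral lie in a ball of radius $o(1)$, uniformly in $E$. Otherwise compactness would produce a subspace with two regular stationary points. At a regular stationary point we have $W\subset W_0$ and $H_W\le-I$. By compactness again, $H_W\le-I/2$ throughout the small ball, so the gradient map is injective there in normal coordinates. The space of rays of $E$ and the unit ball of $\mathbb C^j$ both have volume $\pi^j/j!$. A change of variables therefore gives $Z_r(E)\le1+o(1)$, uniformly in $E$.

Average over a uniform $E$. Then $a$ is uniform in $\mathbb P$, and $W$ is a uniform $j$-dimensional subspace of $a^\perp$. The ratio $|\nabla_W|^2/|\nabla u|^2$ has the law $\mathrm{Beta}(j,d+1-j)$, so
$$\Pr(|\nabla_W|<r\mid a)\sim\binom dj\left(\frac r{|\nabla u|}\right)^{2j}.$$
Conditioned on this event, $W$ tends to a uniform subspace of $W_0$. By Fatou's lemma,
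$$\binom dj\int_K|\nabla u|^{-2j}\,\mathbb E_{W\subset W_0}\det(S|_W)\,d\mu\le1.$$

If a positive matrix $S$ is divided into $d$ blocks, the geometric mean of its principal minors formed from $j$ blocks is at least $(\det S)^{j/d}$. This is Han's inequality for a Gaussian vector [17, Sec. 17.6]. Applying it in a random complex basis gives $\mathbb E_W\det(S|_W)\ge(\det S)^{j/d}$. Using Eq. (4) and exhausting $A$, we obtain the first of the inequalities
$$\binom dj\mu(A)\,\mathbb E_\pi D^{j/d}\le1,\qquad\binom dj\mu(B)\,\mathbb E_\pi D^{-(d-j)/d}\le1.$$
The second follows by exchanging $A$ with $B$ and $j$ with $d-j$, since $D'\ge1/D$. The cases with exponent zero are trivial.

Raise these inequalities to the powers $1-j/d$ and $j/d$, and multiply them. By Hölder's inequality, the resulting product of expectations is at least 1. Hence
$$\binom dj\mu(A)^{1-j/d}\mu(B)^{j/d}\le1 .$$
Summing over $j=0,\dots,d$ proves the lemma. $\square$

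From now on, let $\epsilon=\sqrt{5\ln N/N}$. Since $y^{d/N}\le y+2/N$ for $y\in[0,1]$, separated sets satisfy
$$\mu(A)^{1/N}+\mu(B)^{1/N}\le1+\epsilon^2. \tag{5}$$

### A. Sets with a prescribed overlap

We next show that $A$ must be smaller if $B$ contains rays having small overlap with it. The rearrangement step follows the treatment of restricted Minkowski sums by Szarek and Voiculescu [18].

**Lemma 2.** *For each $\tau\in(0,1)$ there is a random variable $q\in[0,1]$, with $|\sqrt q-\sqrt\tau|\le5\epsilon$, that has the following property. Given $\psi$, draw $q$, and then draw $\phi$ uniformly subject to $|\langle\psi|\phi\rangle|^2=q$. If $A$ and $B$ are separated and $\Pr(\phi\in B\mid\psi)\ge N^{-4}$ for all $\psi\in A$, then*
$$\mu(A)^{1/N}\le\frac{(\sqrt\tau+2\epsilon)^2}{1+\tau}.$$

*Proof.* Let $X$ and $Z$ be independent and uniform in the balls of $\mathbb C^N$ with squared radii $\tau$ and $1-\tau$. Let $G$ be the event
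$$|X|^2\ge(1-\epsilon^2)\tau,\qquad|Z|^2\ge(1-\epsilon^2)(1-\tau),\qquad|\langle X|Z\rangle|\le\epsilon|X|.$$
Each condition fails with probability at most $(1-\epsilon^2)^N\le N^{-5}$, whatever the direction of $X$.

Let $\psi$ and $\phi$ be the rays of $X$ and $X+Z$, and define $q$ as their squared overlap conditioned on $G$. On $G$,
$$1-3\epsilon\le|X+Z|^2\le1+2\epsilon\sqrt\tau,\qquad\big|\,|\langle\psi|X+Z\rangle|-\sqrt\tau\,\big|\le2\epsilon.$$
Hence $|\sqrt q-\sqrt\tau|\le5\epsilon$. By symmetry, $\phi$ has the conditional law described in the statement.

Write $\alpha=\mu(A)^{1/N}$ and $\beta=\mu(B)^{1/N}$, and assume $\alpha>0$. Restrict $X$ to the cone over $A$. Then, with probability at least $N^{-4}(1-3N^{-5})$, the vector $X+Z$ lies in the cone over $B$ and has squared norm at most $1+2\epsilon\sqrt\tau$.

By the Riesz rearrangement inequality [19, Theorem 3.7], this probability does not decrease if the two truncated cones are replaced by centered balls of the same volumes. Their squared radii are $\tau\alpha$ and $(1+2\epsilon\sqrt\tau)\beta$. The probability exceeds $3N^{-5}$, so the rearranged event meets the analogue of $G$. Therefore
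$$(1+2\epsilon\sqrt\tau)\beta\ge(1-\epsilon^2)(\tau\alpha+1-\tau)-2\epsilon\sqrt\tau .$$
It follows that $\beta\ge\tau\alpha+1-\tau-\epsilon^2-4\epsilon\sqrt\tau$. Together with Eq. (5), this gives
$$(1+\tau)\alpha\le\tau+4\epsilon\sqrt\tau+2\epsilon^2\le(\sqrt\tau+2\epsilon)^2. \qquad\square$$

## III. Application: lower bounds

Take an exact one-way protocol and a uniform state $\psi$. Bob's information is $\lambda=(k,\omega)$, with marginal law $\rho(d\lambda)$. The density of $\psi$ given $\lambda$ is
$$f_\lambda(\psi)=\frac{\rho(k|\psi,\omega)}{\rho(k|\omega)}.$$
The cost is at least $H(k|\omega)\ge I(\psi;\lambda)=\mathbb E\log f_\lambda(\psi)$.

For $J$ copies with independent uniform states, we have $H(k|\omega)\ge\sum_{j\le J}I(\psi_j;\lambda)$. Each copy is itself simulated exactly if the other states are regarded as Alice's private randomness and Bob's other measurements are fixed. As in Ref. [3], it is therefore enough to bound the mutual information for one copy. We do so by bounding the distribution of $\log f_\lambda(\psi)$.

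**Lemma 3.** *If $t>0$ and $\sqrt t+10\epsilon\le\kappa^{-1/2}$, then*
$$\Pr[\log f_\lambda(\psi)>\Lambda(t)]\ge\kappa t-2N^{-3},\qquad\Lambda(t)=N\log\frac{1+t}{(\sqrt t+7\epsilon)^2}-4\log N.$$

*Proof.* Put $\sqrt\tau=\sqrt t+5\epsilon$ and draw $q$ as in Lemma 2, so that $t\le q\le1/\kappa$. We construct a state and a measurement in $\mathcal M_\kappa$ with at most $N$ rank-1 effects, each along a ray $\phi_i$ with $|\langle\psi|\phi_i\rangle|^2=q$. These effects will have total probability $\kappa q$. One further effect completes the measurement.

Let $e_0,\dots,e_{N-1}$ be an orthonormal basis. For integer $\kappa$, take the projectors on $\phi_i=e_i$, $1\le i\le\kappa$, and the state
$$\psi=\sqrt{1-\kappa q}\,e_0+\sqrt q\sum_{i=1}^\kappa e_i .$$
For general $\kappa$, take $\psi=e_0$ and the effects $(\kappa/N)|\phi_i\rangle\langle\phi_i|$, $1\le i\le N$, where
$$\phi_i=\sqrt q\,e_0+\sqrt{\frac{1-q}{N-1}}\sum_{l=1}^{N-1}\zeta^{il}e_l$$
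and $\zeta$ is a primitive $N$-th root of unity. The sum of these effects has eigenvalues $\kappa q$ and $\kappa(1-q)/(N-1)$, both at most 1.

In either case, apply one uniformly random unitary to the state and the measurement. Each pair $(\psi,\phi_i)$ is then distributed as in Lemma 2.

Let $A_\lambda=\{f_\lambda>0\}$. Let $B_\lambda$ be the set of $\phi$ such that $f_\lambda$ vanishes almost everywhere on the rays of $\phi^\perp$. These two sets are separated.

We claim that, almost surely, outcome $i$ occurs only when $\phi_i\in B_\lambda$. To see this, keep $M$ but replace the state by a uniform ray of $\phi_i^\perp$. The new state is still marginally uniform, and outcome $i$ is now impossible. Denoting Bob's response by $P(i|\lambda,M)$, we have
$$\mathbb E_M\int\rho(d\lambda)\,P(i|\lambda,M)\int f_\lambda\,d\mu_{\phi_i^\perp}=0.$$
So $P(i|\lambda,M)=0$ whenever $\phi_i\notin B_\lambda$, almost everywhere for the product of the laws of $\lambda$ and $M$. Their joint law in the original experiment is absolutely continuous with respect to this product, which proves the claim.

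Consequently,
$$\kappa t\le\Pr[\log f_\lambda(\psi)>\Lambda(t)]+\sum_i\Pr[\log f_\lambda(\psi)\le\Lambda(t),\ \phi_i\in B_\lambda].$$
Fix $\lambda$. By Lemma 2, the states of $A_\lambda$ for which $\Pr(\phi_i\in B_\lambda\mid\psi)\ge N^{-4}$ have measure at most $2^{-\Lambda(t)}N^{-4}$. They contribute at most $N^{-4}$ to the $i$-th term, because $f_\lambda\le2^{\Lambda(t)}$ in that term. The other states also contribute at most $N^{-4}$. Summing over $i$ proves the lemma. $\square$

*Proof of the lower bound in Theorem 1.* We may assume $20\epsilon\sqrt\kappa<1$, since otherwise the bound is trivial for large $C$. The negative part of $\log f_\lambda(\psi)$ has mean less than 1. Integrating the quantiles of its positive part and using Lemma 3, we get
$$I(\psi;\lambda)\ge\int_{2N^{-3}}^{1-20\epsilon\sqrt\kappa}\Lambda(v/\kappa)\,dv-1.$$
Moreover,
$$\Lambda(t)\ge N\log(1+1/t)-21N\epsilon/\sqrt t-4\log N.$$
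The integrand of Eq. (1) is decreasing, so the omitted upper interval carries at most a fraction $20\epsilon\sqrt\kappa$ of $g(\kappa)$. The omitted lower interval contributes $o(1/N)$ to $g(\kappa)$. Thus
$$I(\psi;\lambda)\ge Ng(\kappa)(1-20\epsilon\sqrt\kappa)-42N\epsilon\sqrt\kappa-O(\log N).$$
Since $g(\kappa)\ge2$, the bound follows. For integer $\kappa$, only the projective measurements named in the theorem were used. $\square$

*Proof of the lower bound in Theorem 2.* We have $f_\lambda\le1/\rho(k|\omega)$, so Kraft's inequality gives
$$\Pr[\log f_\lambda(\psi)>\ell+\log N]\le1/N.$$
Apply Lemma 3 with any fixed $t<\min\{1/\kappa,\,1/(2^x-1)\}$. Then $\Lambda(t)/N\to\log(1+1/t)>x$, and hence $\liminf\Pr(\ell>xN)\ge\kappa t$. Letting $t$ increase to its limit gives the result. $\square$

## IV. Protocols: upper bounds

Our protocol has two branches. The main one produces each outcome with probability at most slightly above $p_s$. A rarely used branch makes up the difference exactly. For the latter, we use the multiscale construction of Ref. [11] in the following form.

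**Lemma 4.** *Let $R(s|\psi,M)$ be a conditional distribution that is Lipschitz in $\psi$ with constants $L_s(M)$, where $\sum_sL_s\le N^c$ and $c$ is fixed. Then $R$ has an exact one-way simulation with mean length $O(N\log N)$.*

*Proof.* The parties share an integer $j\ge1$, drawn with probability $2^{-j}$. For each $i\le j$, Alice sends the point $\psi_i$ nearest to $\psi$ in a net of radius $r_i=2^{-i}N^{-c}$. This takes $O(N(i+\log N))$ bits, so the mean total is $O(N\log N)$.

Bob computes
$$R_j(s)=\max_{i\le j}\,[R(s|\psi_i,M)-L_sr_i]_+ .$$
This vector increases with $j$, is bounded by $R(\cdot|\psi,M)$, and has mass at least $1-2^{-j}$. Starting from $V_0=0$, let $G_j$ be the normalization of $R_j-V_{j-1}$, and put $V_j=V_{j-1}+2^{-j}G_j$. By induction, $V_j\le R_j$ and $V_j$ has mass $1-2^{-j}$. Bob samples from $G_j$. His output has distribution $\sum_j2^{-j}G_j=\lim_jV_j=R$. $\square$

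The main branch uses rejection sampling from caps, as in Refs. [20,21]. For $t>0$, a *message of level $t$* is the index of the first ray $x$, in a shared sequence of independent uniform rays, such that
$$|\langle x|\psi\rangle|^2\ge\frac1{1+t}.$$
This cap has measure $[t/(1+t)]^{N-1}$. The index is geometric, so a Golomb code has length
$$(N-1)\log(1+1/t)+O(1), \tag{6}$$
both in mean and in probability.

The intersection of two caps whose centers are at distance $r$ contains a cap whose angular radius is smaller by $r$. It follows that the law of $x$ is Lipschitz in $\psi$, in total variation, with constant
$$2N\sqrt{1+1/t}. \tag{7}$$

With a suitable phase, we can write
$$z=\sqrt{1+t}\,x=a\psi+\sqrt t\,y,\qquad a^2=1+t(1-|y|^2),$$
where $y$ is uniform in the unit ball of $\psi^\perp$. Discard zero effects and define
$$w_s=\|M_s\|,\qquad r_s=\operatorname{tr}M_s/N,\qquad c_s=w_s-r_s,\qquad h_s=\langle z|M_s|z\rangle .$$
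All four quantities are known to Bob. Note that $\sum_sr_s=1$ and $\sum_sc_s\le\kappa$. We have
$$h_s-p_s-tr_s=t(1-|y|^2)p_s+2a\sqrt t\,\mathrm{Re}\langle\psi|M_s|y\rangle+t(\langle y|M_s|y\rangle-r_s).$$

The mean of $\langle y|M_s|y\rangle$ is $r_s-p_s/N$, and $|M_s\psi|^2\le w_sp_s$. By concentration of measure on the ball [22], with probability at least $1-N^{-4}$,
$$1-|y|^2=O(\epsilon),\quad|\langle\psi|M_s|y\rangle|=O(\epsilon)\sqrt{w_sp_s},\quad|\langle y|M_s|y\rangle-r_s|=O(\epsilon)w_s .$$
Since $a^2p_s\le p_s+tw_s$, these estimates imply
$$|h_s-p_s-tr_s|\le\delta(p_s+tw_s), \tag{8}$$
where $\delta\ge\epsilon$ is a fixed multiple of $\epsilon$. We call $s$ *accurate* when Eq. (8) holds.

Bob's estimate of $p_s$ is
$$\hat p_s=\frac{h_s-t(r_s+\delta w_s)}{1+\delta}.$$
For an accurate outcome,
$$p_s-2\delta(p_s+tw_s)\le\hat p_s\le p_s. \tag{9}$$

We call $s$ *admissible* if $\hat p_s>tc_s$. In that case $h_s>(1+\delta)tw_s$. On the other hand, $\sqrt{h_s}\le a\sqrt{p_s}+\sqrt{tw_s}$ always. Thus every admissible outcome, accurate or not, satisfies
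$$(1+t)p_s>\delta^2tw_s/9. \tag{10}$$
Bob will output only admissible outcomes, and Eq. (10) will control the rare inaccurate runs.

*Proof of the upper bounds in Theorems 1 and 2.* Let $\eta=14\delta$ and $T=(1-\eta)/\kappa$. The parties share a uniform $t\in(0,T)$, and Alice sends a message of level $t$. Bob uses a two-stage rule in the spirit of Walker's alias method [23].

1. He picks a candidate $s$ with probability $c_s/\kappa$, and no candidate with the remaining probability. If the candidate is admissible, he outputs it.
2. Otherwise he outputs $s$ with probability $\hat e_s/\hat\Sigma$, where $\hat e_s=[\hat p_s-Tc_s]_+$ and $\hat\Sigma=\sum_s\hat e_s$.

Since $\sum_sh_s=1+t$ and $T\sum_sw_s\le2$, we always have $\sum_s\hat p_s\ge1-3\delta$. Hence $\hat\Sigma\ge11\delta$, and the rule is well defined. Every output is admissible. Also $\hat e_s\le2w_s$, so for any $t$ and $x$ the probability of outputting $s$ is at most $w_s/\delta$.

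Let $Q_s$ be the overall probability of output $s$. Put $e_s=[p_s-Tc_s]_+$ and $\Sigma=\sum_se_s$, and note that $\Sigma\ge\eta$. Call a run *good for $s$* if $s$ is accurate and the inaccurate outcomes have total Born probability at most $\delta$. By Markov's inequality, for each $t$ a run is bad for $s$ with probability at most $2N^{-4}/\delta$.

In the first stage, candidate $s$ and a level in $dt$ occur with probability $c_s\,dt/(1-\eta)$. An accurate and admissible $s$ has $tc_s<p_s$. Good runs therefore contribute at most $(p_s-e_s)/(1-\eta)$ to $Q_s$ in this stage.

Conversely, an accurate $s$ is admissible whenever $tc_s<p_s-2\delta(p_s+Tw_s)$. Since $\sum_s(p_s+Tw_s)\le3$, the first stage produces an output with probability at least $(1-\Sigma-7\delta)/(1-\eta)$. So the second stage is reached with probability at most
$$\frac{\Sigma-7\delta}{1-\eta}.$$
In a run that is good for $s$, Eq. (9) gives $\hat e_s\le e_s$ and $\hat\Sigma\ge\Sigma-7\delta$. Good runs thus contribute at most $e_s/(1-\eta)$ in the second stage.

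By Eq. (10), output $s$ requires $t<18p_s/(\delta^2w_s)$. Since $1/T\le2N$, bad runs contribute at most
$$\frac{18p_s}{T\delta^2w_s}\cdot\frac{2N^{-4}}{\delta}\cdot\frac{w_s}{\delta}\le\delta p_s .$$
Altogether,
$$Q_s\le\Big(\frac1{1-\eta}+\delta\Big)p_s\le\frac{p_s}{1-\theta},\qquad\theta=15\delta .$$

It follows that
$$R(s|\psi,M)=\frac{p_s-(1-\theta)Q_s}{\theta}$$
is a probability distribution. Averaging Eq. (7) over $t$ shows that $Q_s$ is Lipschitz with constant $8N^{3/2}w_s/\delta$. Hence $R(s|\cdot,M)$ is Lipschitz with constant at most $N^3w_s$, and Lemma 4 applies.

The parties use a shared coin to run the main branch with probability $1-\theta$, and the protocol for $R$ otherwise. The output distribution is exactly $p_s$. By Eqs. (1) and (6), the mean length is at most
$$Ng(1/T)+O(1)+O(\theta N\log N).$$
Since $g'(\kappa)=\log(1+1/\kappa)$, we have $g(1/T)\le g(\kappa)+O(\delta)$. This proves the upper bound in Eq. (2).

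Finally, $\theta\to0$ and $\kappa t$ tends to a uniform variable $V$ on $(0,1)$. By Eq. (6), $\ell/N$ converges in distribution to $\log(1+\kappa/V)$ for every $\psi$. This completes Theorem 2. $\square$

### A. Feedback

With feedback, Bob can first select an outcome and then request the level needed to make it admissible.

*Proof of Theorem 3.* Let $\Delta=1/\lceil N^{1/5}\rceil$. At any level $t\le1/\Delta$, Eq. (9) gives $p_s-\Delta/2\le\hat p_s\le p_s$ for accurate outcomes. Let $\bar c_s$ be $c_s$ rounded up to a positive multiple of $\Delta$. The protocol is as follows.

1. Alice sends a message of level $1/\Delta$, which costs $O(N\Delta)$ bits.
2. Bob rounds $[\hat p_s-\Delta]_+$ down to a multiple $\sigma_s$ of $\Delta$. If $\sum_s\sigma_s>1-\Delta$, he resets all $\sigma_s$ to zero. He selects $s$ with probability $\sigma_s$, and announces $t=\sigma_s/\bar c_s\in[\Delta,1/\Delta]$ using $O(\log N)$ bits.
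3. Alice sends a fresh message of level $t$. Bob outputs $s$ if it is admissible for this message.

If no outcome is selected, or the selected one is not admissible, Bob announces a failure.

Let $Q_s$ be the probability that these steps output $s$. Then $Q_s\le[p_s-\Delta]_++N^{-4}$. Furthermore, $\sigma_s>0$ requires $w_s\ge\Delta^2/2$. By Eq. (10), $Q_s>0$ therefore requires $p_s\ge\delta^2\Delta^3/36\ge N^{-2}$. These two facts give $Q_s\le p_s$.

The failure probability is at least $\Delta$. If all estimates are accurate, no reset occurs, $\sigma_s\ge p_s-3\Delta$, and the selected outcome is admissible. So the failure probability is also $O(m\Delta)$.

After a failure, the parties simulate
$$\frac{p_s-Q_s}{1-\sum_{s'}Q_{s'}}.$$
By Eq. (7), its Lipschitz constants are polynomial in $N$, so Lemma 4 applies. This makes the protocol exact at an extra mean cost of $O(m\Delta N\log N)$.

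By concavity of the logarithm, the mean cost of step 3 is at most
$$N\sum_s\sigma_s\log\Big(1+\frac{\bar c_s}{\sigma_s}\Big)+O(1)\le N\log\Big(1+\sum_s\bar c_s\Big)+O(1).$$
Since $\sum_s\bar c_s\le m-1+m\Delta$, the upper bound follows.

For the lower bound, we adapt the argument of Ref. [6]. Let Bob test the rank-1 event $\phi$. For fixed $\omega$ and transcript $k$, the probability of this transcript together with a positive answer factorizes as $F(\psi)G(\phi)$. The answer is never positive on orthogonal inputs, so $A=\{F>0\}$ and $B=\{G>0\}$ are separated for almost every $\omega$ and every $k$.

Now take $\phi=\psi$ uniform. The answer is then certainly positive, and the law of $\psi$ given $(k,\omega)$ is supported on $A\cap B$. By Eq. (5), this set has measure at most $[(1+\epsilon^2)/2]^N$. Therefore
$$H(k|\omega)\ge I(\psi;k,\omega)\ge N-N\log(1+\epsilon^2)=N-O(\log N).\qquad\square$$

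## V. Conclusion

We have shown that the one-way communication complexity of a noiseless channel of dimension $N$ is $Ng(\kappa)$ to leading order, where $\kappa\ge1$ bounds the robustness of the allowed measurements. For $m$ outcomes, $\kappa=m-1$, and the hardest measurements can be taken to have $m-1$ rank-1 events. For fixed $m$, feedback saves at least $N(m-1)\log[m/(m-1)]-o(N)$ bits. With two outcomes, this is the exact saving.

Our bounds concern large dimensions and do not improve the numerical values of Ref. [3] for $N\le4$. When $\kappa$ is comparable to $N$, they leave a gap of order $N\log\log N$, so the conjectured bound $N\log N$ is established here only to leading order. Whether the two-way cost $N\log m$ is optimal for fixed $m\ge3$ remains open.
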